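\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lc}{\lesssim}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A short proof of the variation norm Carleson theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Oberlin, Seeger, Tao, Thiele and
Wright on the $r$-variation of partial Fourier sums and integrals, for
all $r>2$ and $r'<p<\infty$, together with its endpoint $p=r'$. The proof
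combines a Vitali type selection with a local form of L\'epingle's
inequality. It needs no model operators, no energy and no density. Two
appendices contain the transference to the circle and an improvement of
the endpoint from restricted weak type to weak type.
\end{abstract}

\maketitle

\section{Introduction}

Write $e(x)=e^{2\pi ix}$, and let
\[
S_nf(x)=\sum_{|k|\le n}\widehat f_k\,e(kx),\qquad n=0,1,2,\dots,
\]
be the partial sums of the Fourier series of a function $f$ on
$\bbT=\R/\Z$. Carleson \cite{carleson} proved that they converge almost
everywhere if $f\in L^2$, and Hunt \cite{hunt} showed that
$f\mapsto\sup_n|S_nf|$ is bounded on $L^p$ for $1<p<\infty$. Other proofs
are due to Fefferman \cite{fefferman} and to Lacey and Thiele \cite{lt}.

The convergence can be quantified by variation norms. For a function $G$
on a set $Q\subset\R$ put
\[
\|G\|_{V^r(Q)}=\sup\Big(\sum_{\ell=1}^K
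|G(\xi_\ell)-G(\xi_{\ell-1})|^r\Big)^{1/r},
\]
where $\xi_0<\dots<\xi_K$ runs through the finite increasing sequences in
$Q$. This is zero if $Q$ has fewer than two points. Let $r'=r/(r-1)$. The
aim of this paper is to give a simple proof of the following two results
of Oberlin, Seeger, Tao, Thiele and Wright \cite{osttw}, who also showed
that the conditions on $p$ and $r$ are sharp.

\begin{theorem}\label{thm:circle}
If $r>2$ and $r'<p<\infty$, then
\[
\big\|\,\|S_nf\|_{V^r(n\ge0)}\big\|_{L^p(\bbT)}
\le C_{p,r}\|f\|_{L^p(\bbT)}.
\]
The same operator is bounded from $L^{r',1}(\bbT)$ to
$L^{r',\infty}(\bbT)$.
\end{theorem}

Theorem \ref{thm:circle} is a consequence (see Appendix
\ref{app:transference}) of its counterpart for the partial Fourier
integrals of a Schwartz function on the line,
\[
\cS[f](\xi,x)=\int_{-\infty}^\xi\widehat f(\eta)e(\eta x)\,d\eta,
\qquad \widehat f(\eta)=\int f(y)e(-\eta y)\,dy.
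\]

\begin{theorem}\label{thm:line}
If $r>2$ and $r'<p<\infty$, then $\cS$ has bounded extensions
$L^p\to L^p(V^r)$ and $L^{r',1}\to L^{r',\infty}(V^r)$, the variation
being taken in $\xi$.
\end{theorem}

With a few more lines, given in Appendix \ref{app:weak}, the method shows
that $L^{r',1}$ may be replaced by $L^{r'}$ in both theorems. We are not
aware of an earlier proof of this weak type bound.

The proof in \cite{osttw} follows the scheme of \cite{lt}. The variation
is linearized and discretized, and the resulting multitiles are sorted
into trees by two quantities: a square function of $f$, called energy,
and a density attached to the linearizing functions. Do and Lacey
\cite{dolacey} extended the argument to weighted spaces. It was recast in
terms of outer measures by Uraltsev \cite{uraltsev}, see also
\cite{ddu,au}, and it was simplified by Benea and Muscalu \cite{bm}, who
removed the $BMO$ estimate for the counting function of the trees. These
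proofs retain, in some form, an energy estimate, a density estimate, and
a tree estimate involving both.

We work with only one quantity, the size of a single wave packet
coefficient of $f$. The coefficients larger than $\delta$ are covered by
tops $(I_T,\xi_T)$ with $\sum|I_T|\lc\delta^{-2}\|f\|_2^2$. To each top
we attach a function $v_T$ which has size $\delta$ on average over $I_T$,
and we show that the tops at level $\delta$ contribute
$O((\sum_Tv_T(x)^r)^{1/r})$ to the $r$-variation at $x$. The $r$th power
of this expression has integral $O(\delta^{r-2}\|f\|_2^2)$, and the levels
can be summed because $r>2$.

Several ideas used here are known from work on the maximal operator.
Pointwise arguments without density go back to Carleson; Demeter
\cite[\S4]{demeter} explains such an argument for Walsh series. The
closest predecessors of our proof are two recent papers. Fragkos and
Krause \cite{fk} prove the maximal theorem by selecting tops for the large
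local Fourier coefficients, cutting the scales into blocks according to
the size of these coefficients, and replacing $f$ on each block by a
bounded function. Di Plinio \cite{diplinio} proves it in UMD spaces from
a packing estimate for single tiles and a phase space projection bounded
by single tile sizes. Such projections appear earlier in \cite{mtt,fst},
and they are related to the Calder\'on--Zygmund decomposition of
distributions \cite[Ch.~III]{stein}. For variation norms of Walsh series
in UMD spaces see \cite{cjow}.

To reach every $r>2$ one cannot lose a fixed power of $\delta$, and one
has to follow the dependence on $\xi$. We add two devices for this
purpose. The first is a one-line formula for the bounded replacement of
$f$, by mollification at a variable scale (Section \ref{sec:tree}). The
second is an approximation of $\xi\mapsto\cS[f](\xi,x)$ by the
restrictions of a smooth function on a half plane to a decreasing
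sequence of Lipschitz graphs (Section \ref{sec:pointwise}). The tops are
selected in Section \ref{sec:tops}, and the levels are summed in Section
\ref{sec:conclusion}.

We quote four classical results: the Hardy--Littlewood maximal theorem,
the $L^q$ boundedness of the Riesz projections for $1<q<\infty$, the
Marcinkiewicz interpolation theorem, and L\'epingle's inequality in the
form \eqref{lepingle}. We use neither the Carleson--Hunt theorem nor any
other result of time-frequency analysis.

\medskip
\noindent{\it Some notation.} The constants implicit in $\lc$ and
$O(\cdot)$ depend only on the exponents and on fixed bump functions. We
write $M$ for the centered Hardy--Littlewood maximal operator, and $3I$
for the concentric triple of an interval $I$. For $f\in L^2(\R)$ let
\[
\cV^rf(x)=\Big\|\int_0^\xi\widehat f(\eta)e(\eta x)\,d\eta
\Big\|_{V^r(\xi\in\R)}.
\]
This is defined for every $x$, and for Schwartz $f$ it is the
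$r$-variation of $\cS[f](\cdot,x)$. In Sections
\ref{sec:tops}--\ref{sec:pointwise} the exponent $r>2$ and the function
$f\in L^2(\R)$ are fixed.

\section{Wave packets and tops}\label{sec:tops}

Let $w_t(y)=t^{-1}(1+|y|/t)^{-3}$. We call $\phi$ a {\it wave packet at}
$(x,\xi,t)\in\R\times\R\times(0,\infty)$ if
\[
|\phi(y)|\le w_t(y-x)\ \text{ for all }y,\qquad
\supp\widehat\phi\subset[\xi-1/t,\,\xi+1/t].
\]
In the spirit of \cite{df} we use all wave packets at once, and put
\[
A(x,\xi,t)=\sup\big\{|\langle f,\phi\rangle|:\
\phi\text{ is a wave packet at }(x,\xi,t)\big\}.
\]
The function $w_t$ is even, decreasing in $|y|$, has integral one, and is
bounded by $1/t$. Hence
\begin{equation}\label{Abound}
A(x,\xi,t)\le Mf(x),\qquad A(x,\xi,t)\le t^{-1/2}\|f\|_2.
\end{equation}
Comparing two translates of $w_t$ we also get
\begin{equation}\label{Ashift}
A(u,\xi,t)\le(1+|u-x|/t)^3A(x,\xi,t).
\end{equation}

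A {\it top} is a pair $T=(I_T,\xi_T)$ consisting of a bounded open
interval and a real number. We associate with it the function
\[
c_T(\xi)=|\xi-\xi_T|+|I_T|^{-1}.
\]
The next proposition is the single tile case of the usual $TT^*$
argument, cf.\ \cite{lt}.

\begin{proposition}\label{prop:tops}
For every $\delta>0$ there is an at most countable family $\T$ of tops
such that, for all $x,\xi\in\R$ and $h>0$,
\begin{equation}\label{cover}
A(x,\xi,8/h)>\delta\quad\Longrightarrow\quad
x\in I_T\text{ and }c_T(\xi)<h\text{ for some }T\in\T,
\end{equation}
and such that, for every bounded interval $J$,
\begin{equation}\label{packing}
\sum_{T\in\T}|I_T|\lc\delta^{-2}\|f\|_2^2,\qquad
\sum_{T\in\T:\,I_T\subset J}|I_T|\lc\delta^{-2}\|f\|_\infty^2|J|.
\end{equation}
\end{proposition}

\begin{proof}
Call $(x,\xi,t)$ heavy if $A(x,\xi,t)>\delta$, and assign to it the
rectangle $(x-t,x+t)\times(\xi-2/t,\xi+2/t)$. By \eqref{Abound} the scales
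$t$ of the heavy triples are bounded above. Go through the ranges
$2^k<t\le2^{k+1}$ in decreasing order. In each range choose a maximal
family of heavy triples whose rectangles are disjoint from one another and
from those chosen before. Let $(x_j,\xi_j,t_j)$ be all the chosen triples,
and take as tops the pairs $(I_j,\xi_j)$ with $I_j=(x_j-3t_j,x_j+3t_j)$.

The rectangle of any heavy triple $(x,\xi,t)$ meets a chosen rectangle
with $t_j>t/2$. Then $x\in I_j$ and
$|\xi-\xi_j|+|I_j|^{-1}<6/t+1/(3t)<8/t$. This is \eqref{cover}.

For \eqref{packing}, restrict $j$ to a finite set of indices with
$I_j\subset J$. Choose wave packets $\phi_j$ at $(x_j,\xi_j,t_j)$ with
$\langle f,\phi_j\rangle>\delta$. With $x_J$ the center of $J$, put
\[
P(y)=1+i\,\frac{y-x_J}{|J|},\qquad\Phi_j=t_jP\phi_j,\qquad
\chi_j(y)=\frac{t_j^2}{t_j^2+(y-x_j)^2}.
\]
Since $|P(y)|\le2(1+|y-x_j|/t_j)$, we have $|\Phi_j|\lc\chi_j$. For
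$t_k\le t_j$ the semigroup law for Poisson kernels gives
\[
|\langle\Phi_j,\Phi_k\rangle|\lc\int\chi_j\chi_k
=\frac{\pi t_jt_k(t_j+t_k)}{(t_j+t_k)^2+(x_j-x_k)^2}
\lc\int_{x_k-t_k}^{x_k+t_k}\chi_j.
\]
Multiplication by a polynomial does not enlarge the Fourier support, so
this inner product vanishes unless $|\xi_j-\xi_k|<2/t_k$. For fixed $j$,
the rectangles of the indices $k$ satisfying this inequality all meet the
line $\R\times\{\xi_j\}$. Their intervals $(x_k-t_k,x_k+t_k)$ are therefore
disjoint. It follows that
$\|\sum_j\Phi_j\|_2^2\lc\sum_j\int\chi_j\lc\sum_jt_j$, and hence
\[
\delta\sum_jt_j\le\Big\langle f/\overline P,\sum_j\Phi_j\Big\rangle
\lc\|f/P\|_2\Big(\sum_jt_j\Big)^{1/2}.
\]
Now $\|f/P\|_2^2\le\min(\|f\|_2^2,\pi\|f\|_\infty^2|J|)$, and any finitely
many $I_j$ lie in some $J$. Both estimates in \eqref{packing} follow.
\end{proof}

\section{A local L\'epingle inequality}\label{sec:tree}

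We first smooth the frequency cutoff. Fix a smooth function
$\nu:\R\to[0,1]$ which equals $1$ on $(-\infty,-\frac18]$ and $0$ on
$[\frac18,\infty)$. For $h>0$ let
\[
U_x(\xi,h)=U^f_x(\xi,h)=\int\Big[\nu\Big(\frac{\eta-\xi}h\Big)
-\one_{(-\infty,0)}(\eta)\Big]\widehat f(\eta)e(\eta x)\,d\eta.
\]
For each $x$ this is a smooth function on the upper half plane, with
boundary values
\begin{equation}\label{boundary}
U_x(\xi,0+)=\int_0^\xi\widehat f(\eta)e(\eta x)\,d\eta.
\end{equation}
A derivative of order $k\ge1$ of the bracket with respect to $(\xi,h)$ has
the form $h^{-k}\mu((\eta-\xi)/h)$, where $\mu$ is smooth and supported in
$[-\frac18,\frac18]$. Moreover $\mu((\eta-\xi)/h)e(-\eta x)$ is the Fourier
transform of a bounded multiple of a wave packet at $(x,\xi,8/h)$. Thus
\begin{equation}\label{gradient}
h|\nabla U_x(\xi,h)|+h^2|\nabla^2U_x(\xi,h)|\lc A(x,\xi,8/h).
\end{equation}

L\'epingle's martingale inequality \cite{lepingle} has the following
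standard version for convolutions, see \cite{bourgain,jkrw,cjrw,jsw}. If
$\varphi$ is a Schwartz function and $\varphi_t=t^{-1}\varphi(\cdot/t)$,
then
\begin{equation}\label{lepingle}
\big\|\,\|\varphi_t*g\|_{V^r(t>0)}\big\|_q\le C_{\varphi,q,r}\|g\|_q,
\qquad r>2,\quad1<q<\infty.
\end{equation}
This controls $U_x$ along rays of slope $\pm1$. Indeed, fix a sign, let
$m(\eta)=\nu(3\eta\mp1)$, and substitute $t=1/(3s)$. The multiplier
defining $U^g_x(\pm s,s)$ is then $m(t\eta)-\one_{(-\infty,0)}(\eta)$. On
each of the half lines $\eta>0$ and $\eta<0$, the function
$m-\one_{(-\infty,0)}$ agrees with a function in $C_c^\infty(\R)$. Applying
\eqref{lepingle} to the two Riesz projections of $g\in L^2\cap L^q$, we
obtain
\begin{equation}\label{rays}
\big\|\,\|U^g_x(\pm s,s)\|_{V^r(s>0)}\big\|_{L^q(dx)}\lc\|g\|_q.
\end{equation}
For later use, note that for every $g\in L^2$
\begin{equation}\label{psi}
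t\frac{d}{dt}\,U^g_x\Big(\pm\frac1{3t},\frac1{3t}\Big)=\psi_t*g(x),
\qquad\text{where }\widehat\psi(\eta)=\eta\,m'(\eta),
\end{equation}
and that $\widehat\psi$ is supported in $[-\frac12,\frac12]$.

We now show that, down to the scale at which a coefficient first exceeds
$\delta$, the function $f$ behaves as if it were bounded by $\delta$.

\begin{proposition}\label{prop:tree}
Let $I$ be a bounded interval, $\theta\in\R$ and $\delta>0$. Put
\begin{align*}
\sigma(x)&=\sup\{t>0:A(x,\theta,t)>\delta\}\qquad(\sup\emptyset=0),\\
v^\pm_{I,\theta,\delta}(x)&=
\|U_x(\theta\pm s,s)\|_{V^r(\{s>0:\ \sigma(x)<1/(3s)\le|I|\})}.
\end{align*}
Then $\|v^\pm_{I,\theta,\delta}\|_{L^q(I)}\lc\delta|I|^{1/q}$ for
$1<q<\infty$.
\end{proposition}

\begin{proof}
By \eqref{Abound} and \eqref{Ashift}, $\sigma$ is bounded and lower
semicontinuous. The variation may be taken over rational $s$, so it is
measurable. Replacing $f(y)$ by $e(-\theta y)f(y)$, we may assume that
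$\theta=0$. Note that the class of wave packets at $(x,0,t)$ is closed
under complex conjugation.

For $\eps>0$ consider the $1$-Lipschitz function
\[
\tau(u)=\eps+\inf_{x\in I}\big(\sigma(x)+|u-x|\big).
\]
It satisfies $\tau(u)\ge\eps+\dist(u,I)$, and $\tau\le\sigma+\eps$ on $I$.
By monotone convergence it is enough to estimate, uniformly in $\eps$, the
variation over the range $\tau(x)\le t\le|I|$, where $t=1/(3s)$. If
$t\ge\tau(u)$, then $t>\sigma(x)+|u-x|$ for some $x\in I$. So
\eqref{Ashift} gives
\begin{equation}\label{good}
A(u,0,t)\le8\delta\qquad\text{whenever }t\ge\tau(u).
\end{equation}

\medskip
\noindent{\it The bounded replacement.} Fix a Schwartz function $\kappa$
with $\int\kappa=1$ and $\supp\widehat\kappa\subset[-\frac12,\frac12]$.
For $0<t\le|I|$ let $\rho(u)=\min(\tau(u),t)$ and $z=(u-y)/\rho(u)$. For
almost every $u$ define
\[
K_t(u,y)=\kappa(z)\frac{\partial z}{\partial u}
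=\frac{\kappa(z)(1-\rho'(u)z)}{\rho(u)},\qquad
g_t(u)=\int K_t(u,y)f(y)\,dy.
\]
Since $z\to\pm\infty$ as $u\to\pm\infty$, we have
\begin{equation}\label{unity}
\int K_t(u,y)\,du=1\qquad\text{for every }y.
\end{equation}
As a function of $y$, the kernel has Fourier support in
$\{|\eta|\le1/(2\rho(u))\}$, and
\begin{equation}\label{Kbound}
|K_t(u,y)|\lc\rho(u)^{-1}(1+|z|)^{-10}.
\end{equation}
In particular $|g_t(u)|\lc A(u,0,\rho(u))$. Set
\[
g=g_{|I|}\one_{\{\tau<|I|\}}.
\]
Then $|g|\lc\delta\one_{3I}$ by \eqref{good}. Moreover $g_t=g$ almost
everywhere on the open set $\{\tau<t\}$, since $\rho=\tau$ there.

By \eqref{rays}, the variation of $U^g_x(\pm s,s)$ has $L^q$ norm
$O(\delta|I|^{1/q})$. By \eqref{psi}, the variation of
$U^{f-g}_x(\pm s,s)$ over our range is at most
\[
E(x)=\int_{\tau(x)\le t\le|I|}|\psi_t*(f-g)(x)|\,\frac{dt}t.
\]
It remains to show that $\|E\|_{L^q(I)}\lc\delta|I|^{1/q}$.

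\medskip
\noindent{\it The error at one scale.} Fix $x\in I$ and
$\tau(x)\le t\le|I|$, and write $L=1+|u-x|/t$. We have
\begin{equation}\label{growth}
A(u,0,\rho(u))\le8\delta L^3\qquad\text{for all }u.
\end{equation}
If $\rho(u)=\tau(u)$, this is contained in \eqref{good}. If $\rho(u)=t$,
it follows from \eqref{Ashift} and from \eqref{good} at the point $x$.

The function $\rho$ is bounded above and away from zero. So we may use
Fubini's theorem and \eqref{unity} to write
\[
\psi_t*(f-g_t)(x)=\int\!\!\int f(y)
\big[\psi_t(x-y)-\psi_t(x-u)\big]K_t(u,y)\,dy\,du.
\]
Since $|u-y|=\rho(u)|z|\le t|z|$, the mean value theorem gives
\[
|\psi_t(x-y)-\psi_t(x-u)|\lc\rho(u)\,t^{-2}L^{-6}(1+|z|)^7.
\]
The function of $y$ which multiplies $f(y)$ has Fourier support in
$\{|\eta|\le1/(2t)+1/(2\rho(u))\}$, hence in $\{|\eta|\le1/\rho(u)\}$. By
\eqref{Kbound} it is therefore $O(\rho(u)t^{-2}L^{-6})$ times a wave
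packet at $(u,0,\rho(u))$. By \eqref{growth}, the inner integral is
$O(\delta\rho(u)t^{-2}L^{-3})$.

The same bound holds for $(g_t-g)(u)\psi_t(x-u)$. Indeed, this vanishes
almost everywhere on $\{\tau<t\}$, and elsewhere $\rho(u)=t$ and
$|g_t(u)-g(u)|\lc\delta L^3$. Adding the two contributions, we get
\[
|\psi_t*(f-g)(x)|\lc\delta\int
\frac{t\,\min(\tau(u),t)}{(t+|u-x|)^3}\,du.
\]

\medskip
\noindent{\it Integration over the scales.} For $u\notin3I$ use
$\min(\tau(u),t)\le t$ and $|u-x|\ge|I|$. These $u$ contribute $O(\delta)$
to $E(x)$. For $u\in3I$ use $\min(\tau(u),t)\le\tau(u)$ and integrate over
$t\ge\tau(x)$. As $\tau(u)+|u-x|\le2(\tau(x)+|u-x|)$, the result is
\[
E(x)\lc\delta+\delta D(x),\qquad
D(x)=\int_{3I}\frac{\tau(u)}{(\tau(u)+|u-x|)^2}\,du.
\]
The function $D$ is a Marcinkiewicz integral, and it is estimated by the
usual duality argument: for $F\ge0$,
\[
\int DF\le2\int_{3I}MF\lc|I|^{1/q}\|F\|_{q'}.
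\]
Thus $\|D\|_q\lc|I|^{1/q}$, which completes the proof.
\end{proof}

\section{The pointwise estimate}\label{sec:pointwise}

For a top $T$ put $\theta_\pm=\xi_T\mp|I_T|^{-1}$. The graph of $c_T$
consists of the two rays $\{(\theta_\pm\pm s,s):s\ge|I_T|^{-1}\}$. Define
\[
v_{T,\delta}=\big(\delta+v^+_{I_T,\theta_+,\delta}
+v^-_{I_T,\theta_-,\delta}\big)\one_{I_T}.
\]
By Proposition \ref{prop:tree},
\begin{equation}\label{vT}
\|v_{T,\delta}\|_q\lc\delta|I_T|^{1/q},\qquad1<q<\infty.
\end{equation}
This function controls the change in the restriction of $U_x$ to a
Lipschitz graph, when the graph is lowered by taking a minimum with $c_T$.

\begin{lemma}\label{lem:cone}
Let $x\in I_T$. Let $b:\R\to(0,\infty)$ be a $1$-Lipschitz function such
that $A(x,\xi,8/h)\le\delta$ whenever $0<h\le b(\xi)$. Then
\[
G_T(\xi)=U_x\big(\xi,\min(b(\xi),c_T(\xi))\big)-U_x(\xi,b(\xi))
\]
satisfies $\|G_T\|_\infty+\|G_T\|_{V^r(\R)}\lc v_{T,\delta}(x)$.
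\end{lemma}

\begin{proof}
We treat $\xi\ge\xi_T$; the argument for $\xi\le\xi_T$ is symmetric. Write
$\theta=\theta_+$ and $\xi=\theta+s$ with $s\ge|I_T|^{-1}$. Put
\[
\beta=b(\theta),\qquad\gamma(s)=\max(b(\theta+s)-s,\,0).
\]
As $b$ is $1$-Lipschitz, $\gamma$ is Lipschitz and nonincreasing, and
$0\le\gamma\le\beta$. We have
\begin{equation}\label{G}
G_T(\theta+s)=U_x(\theta+s,s)-U_x(\theta+s,s+\gamma(s)).
\end{equation}
On and below the graph of $b$, \eqref{gradient} gives
$|\nabla U_x|\lc\delta/h$ and $|\nabla^2U_x|\lc\delta/h^2$.

Consider first the range $s\le\beta/25$. The hypothesis at $\xi=\theta$
shows that the stopping scale in Proposition \ref{prop:tree} satisfies
$\sigma(x)\le8/\beta<1/(3s)$. Hence the first term in \eqref{G} has
$r$-variation at most $v^+_{I_T,\theta,\delta}(x)$ on this range. In the
second term $s+\gamma(s)=b(\theta+s)\ge\beta/2$. So that term has
derivative $O(\delta/\beta)$, and its total variation on this range is
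$O(\delta)$.

Now let $s\ge\beta/25$. If $\gamma$ reaches zero, then $G_T$ vanishes from
there on. While $\gamma(s)>0$, the vertical segment joining the two points
in \eqref{G} lies on or below the graph of $b$. Apply the mean value
theorem on this segment to $U_x$ and to $(\partial_\xi+\partial_h)U_x$.
This gives $|G_T(\theta+s)|\lc\delta\beta/s$ and, almost everywhere,
\[
|G_T'(\theta+s)|\lc\frac{\delta\beta}{s^2}+\frac{\delta|\gamma'(s)|}s.
\]
Since $\int|\gamma'|\le\beta$, the total variation of $G_T$ on the second
range is $O(\delta)$. Finally $G_T$ tends to zero at infinity, so its
supremum is at most its $r$-variation.
\end{proof}

Given $\lambda>0$, let $\delta_n=2^{-n}\lambda$. For $n\ge1$ let $\T_n$ be
the family given by Proposition \ref{prop:tops} for $\delta=\delta_n$, and
set
\[
W_n=\Big(\sum_{T\in\T_n}v_{T,\delta_{n-1}}^r\Big)^{1/r}.
\]

\begin{proposition}\label{prop:pointwise}
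For almost every $x$ with $Mf(x)\le\lambda$,
\[
\cV^rf(x)\lc\sum_{n\ge1}W_n(x).
\]
\end{proposition}

\begin{proof}
By \eqref{packing}, for almost every $x$ all the sets
$\T_n(x)=\{T\in\T_n:x\in I_T\}$ are finite. Fix such an $x$ with
$Mf(x)\le\lambda$, and a constant $H>0$. Define positive $1$-Lipschitz
functions by
\[
b_0=H,\qquad b_n=\min\Big(b_{n-1},\ \min_{T\in\T_n(x)}c_T\Big),
\]
with $b_n=b_{n-1}$ if $\T_n(x)$ is empty. Then
\begin{equation}\label{below}
A(x,\xi,8/h)\le\delta_n\qquad\text{for }0<h\le b_n(\xi).
\end{equation}
This follows from \eqref{Abound} when $n=0$ and from \eqref{cover} when
$n\ge1$.

Let $u_n(\xi)=U_x(\xi,b_n(\xi))$. We claim that
\begin{equation}\label{step}
\|u_n-u_{n-1}\|_{V^r(\R)}\lc W_n(x).
\end{equation}
We may assume that $\T_n(x)$ is not empty. Order this set, and let $Q_T$
consist of those $\xi$ for which $T$ is the first top minimizing
$c_T(\xi)$. Each difference $c_T-c_{T'}$ is monotone, so the sets $Q_T$
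are intervals, possibly empty or degenerate. They partition $\R$. On $Q_T$
the function $u_n-u_{n-1}$ equals the function $G_T$ of Lemma
\ref{lem:cone}, with $b=b_{n-1}$ and $\delta=\delta_{n-1}$. An increasing
sequence enters and leaves each $Q_T$ at most once, and a step from $Q_T$
to $Q_{T'}$ produces an increment of size at most
$\|G_T\|_\infty+\|G_{T'}\|_\infty$. Therefore
\[
\|u_n-u_{n-1}\|_{V^r(\R)}^r\lc\sum_{T\in\T_n(x)}
\big(\|G_T\|_{V^r(\R)}^r+\|G_T\|_\infty^r\big),
\]
and the lemma gives \eqref{step}.

Next, $u_n(\xi)\to U_x(\xi,0+)$ for every $\xi$. This is clear if
$b_n(\xi)\to0$. If instead $b_n(\xi)$ decreases to some $h_0>0$, then
\eqref{below} and \eqref{gradient} show that $U_x(\xi,\cdot)$ is constant
on $(0,h_0]$, and the conclusion is the same.

Finally $|u_0'|\lc\lambda/H$ by \eqref{gradient}. Summing \eqref{step}, we
find for every $R>0$ that
\[
\|U_x(\cdot,0+)\|_{V^r([-R,R])}\lc\frac{R\lambda}H+\sum_{n\ge1}W_n(x).
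\]
The functions $W_n$ do not depend on $H$. Let $H\to\infty$, then let
$R\to\infty$, and recall \eqref{boundary}.
\end{proof}

\section{Conclusion of the proof}\label{sec:conclusion}

\begin{proposition}\label{prop:main}
Let $r>2$ and $f\in L^2(\R)$. Then
\begin{align}
\int_{\{Mf\le\lambda\}}(\cV^rf)^r&\lc\lambda^{r-2}\|f\|_2^2,
&&\lambda>0,\label{main1}\\
\int_\R(\cV^rf)^p&\lc\|f\|_\infty^{p-2}\|f\|_2^2,
&&r<p<\infty.\label{main2}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{vT} and \eqref{packing},
\[
\|W_n\|_r^r\lc\delta_n^r\sum_{T\in\T_n}|I_T|
\lc2^{-n(r-2)}\lambda^{r-2}\|f\|_2^2.
\]
Since $r>2$, Proposition \ref{prop:pointwise} gives \eqref{main1}.

For \eqref{main2} we may assume that $\|f\|_\infty=1$. Take $\lambda=1$,
so that Proposition \ref{prop:pointwise} applies almost everywhere. Let
$a$ be the exponent conjugate to $p/r$, let $F\ge0$ satisfy $\|F\|_a=1$,
and put $F_T=(|I_T|^{-1}\int_{I_T}F^a)^{1/a}$. For $\alpha>0$, the union
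of the intervals $I_T$ with $F_T>\alpha$ is open, and it has measure
$O(\alpha^{-a})$ by the maximal theorem. Apply the second estimate in
\eqref{packing} to its components. Together with the first estimate, this
gives
\[
\sum_{T\in\T_n:\,F_T>\alpha}|I_T|
\lc\delta_n^{-2}\min(\|f\|_2^2,\alpha^{-a}).
\]
By H\"older's inequality and \eqref{vT} with $q=p$,
\[
\int W_n^rF\lc\delta_n^r\sum_{T\in\T_n}|I_T|F_T
\lc\delta_n^{r-2}\int_0^\infty\min(\|f\|_2^2,\alpha^{-a})\,d\alpha
\lc\delta_n^{r-2}\|f\|_2^{2r/p}.
\]
Thus $\|W_n\|_p\lc2^{-n(1-2/r)}\|f\|_2^{2/p}$, and we can again sum in $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Let $|f|\le\one_E$ with $|E|<\infty$, and let $\alpha>0$. Use the maximal
theorem and \eqref{main1} with $\lambda=\alpha^{r'}$ to get
\begin{equation}\label{restricted}
|\{\cV^rf>\alpha\}|\lc\lambda^{-1}|E|+\alpha^{-r}\lambda^{r-2}|E|
=2\alpha^{-r'}|E|.
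\end{equation}
By \eqref{main2} we also have $\|\cV^rf\|_p\lc|E|^{1/p}$ for all
$r<p<\infty$. The Marcinkiewicz theorem \cite[Ch.~V, \S3]{sw} states that
a sublinear operator of restricted weak types $(p_0,p_0)$ and $(p_1,p_1)$
is of strong type $(p,p)$ for $p_0<p<p_1$. Hence
\[
\|\cV^rf\|_p\lc\|f\|_p,\qquad f\in L^2\cap L^p,\quad r'<p<\infty.
\]

For the endpoint let $f\in L^2\cap L^{r',1}$, and put
$E_k=\{2^k\le|f|<2^{k+1}\}$ and $f_k=f\one_{E_k}$. The series
$\sum_{k\in\Z}f_k$ converges to $f$ in $L^2$, so
$\cV^rf\le\sum_k\cV^rf_k$ everywhere. Since $L^{r',\infty}$ is normable,
\eqref{restricted} yields
\[
\|\cV^rf\|_{L^{r',\infty}}\lc\sum_k2^k|E_k|^{1/r'}\lc\|f\|_{L^{r',1}}.
\]
These bounds apply to Schwartz functions, which are dense in $L^p$ and in
$L^{r',1}$. As $V^r$ is a complete norm on the functions of finite
$r$-variation that vanish at $-\infty$, the operator $\cS$ extends as
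claimed.
\end{proof}

\appendix

\section{Transference}\label{app:transference}

We deduce Theorem \ref{thm:circle} by a standard argument. Choose a
Schwartz function $\chi$ with
$\supp\widehat\chi\subset(-\frac12,\frac12)$ and $|\chi|\ge1$ on $[0,1]$.
If $f$ is a trigonometric polynomial, then
\[
\chi(x)S_nf(x)=\cS[\chi f](n+\tfrac12,x)-\cS[\chi f](-n-\tfrac12,x).
\]
Hence $\|S_nf(x)\|_{V^r(n\ge0)}\le2\cV^r(\chi f)(x)$ for $x\in[0,1]$.
Summing over unit intervals, we see that
$\|\chi f\|_{X(\R)}\lc\|f\|_{X(\bbT)}$ for $X=L^p$ and for $X=L^{r',1}$.
So Theorem \ref{thm:line} gives Theorem \ref{thm:circle} for trigonometric
polynomials. These are dense in $X(\bbT)$, and convergence in $X(\bbT)$
implies uniform convergence of each partial sum. Fatou's lemma gives the
general case.

\section{Weak type at the endpoint}\label{app:weak}

\begin{theorem}
For every $r>2$, the endpoint statements of Theorems \ref{thm:circle} and
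\ref{thm:line} hold with $L^{r'}$ in place of $L^{r',1}$.
\end{theorem}

\begin{proof}
Let $p=r'$. By density, homogeneity and the argument of Appendix
\ref{app:transference}, it suffices to show that
$|\{\cV^rf>1\}|\lc\|f\|_p^p$ for $f\in L^2(\R)\cap L^p(\R)$. Put
\[
f_k=f\one_{\{2^k\le|f|<2^{k+1}\}},\qquad\lambda_k=2^{-k(p-1)},\qquad
Y=\{M(|f|^p)\le1\}.
\]
Then $|\R\setminus Y|\lc\|f\|_p^p$. Since $|f_k|\le\lambda_k|f|^p$, we have
$Mf_k\le\lambda_k$ on $Y$. Fix exponents $2<r_0<r<r_1<\infty$. Apply
\eqref{main1} with the exponent $r_i$, and note that $(p-1)(r-2)=2-p$.
This gives
\begin{equation}\label{pieces}
\int_Y\lambda_k^{r-r_i}(\cV^{r_i}f_k)^{r_i}
\lc\lambda_k^{r-2}\|f_k\|_2^2\lc\|f_k\|_p^p,\qquad i=0,1.
\end{equation}

We use an elementary inequality familiar from real interpolation: for
$a_k\ge0$,
\begin{equation}\label{elementary}
\Big(\sum_{k\in\Z}a_k\Big)^r
\lc\sum_{i=0,1}\sum_{k\in\Z}\lambda_k^{r-r_i}a_k^{r_i}.
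\end{equation}
To see this, write the right side as $B^r$, where we may assume that
$0<B<\infty$. Then $a_k\le B(\lambda_k/B)^{1-r/r_i}$ for $i=0,1$. Use
$i=1$ when $\lambda_k\le B$ and $i=0$ otherwise. Summing two geometric
series gives $\sum_ka_k\lc B$.

Now let $\xi_0<\dots<\xi_K$. Apply \eqref{elementary} to
$a_k=|\int_{\xi_{\ell-1}}^{\xi_\ell}\widehat{f_k}(\eta)e(\eta x)\,d\eta|$,
sum in $\ell$, and take the supremum over the sequences. We obtain
\[
(\cV^rf)^r\lc\sum_{i=0,1}\sum_k\lambda_k^{r-r_i}(\cV^{r_i}f_k)^{r_i}.
\]
By \eqref{pieces}, $\int_Y(\cV^rf)^r\lc\sum_k\|f_k\|_p^p=\|f\|_p^p$.
Chebyshev's inequality finishes the proof.
\end{proof}

\end{document}
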